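\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\gts}{\gtrsim}
\newcommand{\st}{\mathrm{st}}

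\title[Unbounded Sobolev orbits for gKdV on $\R$]
{Unbounded Sobolev orbits for generalized KdV type equations on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $\p_tu-\p_xD_x^\al u+\p_xf(u)=0$ on the real line, where $1\le\al\le2$ and $f(u)=\pm|u|^{p-1}u$ or $\pm|u|^p$ with $1<p<3$, $p\ne2$.
We prove that for a generic initial datum in $H^\infty(\R)$, no solution remains bounded in $H^s(\R)$ for any $s$ above the energy exponent $\frac\al2$.
For the generalized KdV equation with $2<p<3$, focusing or defocusing, the solutions are unique and global, stay in $H^3(\R)$ and are bounded in $H^1(\R)$.
Generically, their $H^s$-norms, $1<s\le 3$, exceed $(\log\log t)^\kappa$ along a sequence of times tending to infinity, for every $\kappa<\frac{s-1}3$.
This fails at both endpoints, for the KdV and the modified KdV equations.
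The proof relies on the construction of small solutions that send a fixed fraction of their energy to an arbitrarily high frequency, through a single resonance of high order kept in tune by a slowly varying mean flow.
\end{abstract}
\maketitle

\section{Introduction}

We are interested in the long time behavior of the real-valued solutions of
\begin{align}
\p_tu+L_{\al+1}u+\p_x(f(u))&=0,\qquad t\ge0,\ x\in\R,\label{eq1}\\
u(0,x)&=u_0(x),\label{initial}
\end{align}
where $L_{\al+1}=-\p_xD_x^\al$ with $\al\in[1,2]$, and where $f$ is a non-integer power.

\begin{hyp}\label{hyp1}
There exist $p\in\,]1,3[\,\setminus\{2\}$ and $(a_+,a_-)\in\R^2\setminus\{0\}$ such that $f(y)=a_\pm|y|^p$ for $\pm y\ge0$.
\end{hyp}

The main example is the generalized Korteweg--de Vries (gKdV) equation
\begin{equation}\label{gKdV}
\p_tu+\p_x^3u\pm\p_x(|u|^{p-1}u)=0,
\end{equation}
which is Schamel's equation \cite{Sch} when $p=\frac32$.
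The case $\al=1$ is the generalized Benjamin--Ono equation.
With $F(y)=\int_0^yf$, the mass and the energy
\[
\int_\R u^2dx,\qquad \frac12\int_\R|D_x^{\al/2}u|^2dx-\int_\R F(u)dx
\]
are formally conserved.
Since $p<2\al+1$, they control the $H^{\al/2}$-norm.
We show that, generically, no higher Sobolev norm stays bounded.

\subsection{Previous Results on Growth of Sobolev Norms}

For entire nonlinearities and a large class of dispersive operators, Molinet and Tanaka \cite{MT} proved that \eqref{eq1} is unconditionally locally well-posed in $H^s(\R)$ when $s\ge\frac{5-2\al}4$ and $s>\frac12$.
For $\al\ge\frac54$, under growth or sign conditions on $F$, they deduced that the solutions are global and bounded in $H^{\al/2}(\R)$.
For powers $p<2$, local well-posedness is known for data in weighted spaces that satisfy a pointwise lower bound \cite{LMP,FRRSY}.

Arguments of this kind give no uniform bound above the energy level.
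Such bounds hold for the KdV and modified KdV equations because of their higher conservation laws \cite{MGK}.
For other polynomial nonlinearities, upper bounds that are polynomial in time were obtained in \cite{St,OS,PTV}, following Bourgain \cite{B96}.
The existence of unbounded orbits, which expresses a transfer of energy to arbitrarily high frequencies, is a problem raised by Bourgain \cite{B00} for the Schr\"odinger equation on the torus.
It is stated for the periodic defocusing gKdV equation in \cite{PTV}.

Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions of the cubic Schr\"odinger equation on $\T^2$ with large but finite growth.
Results of this type on the circle can be found in \cite{Giu,MM,LMMT}.
Unbounded orbits were obtained for modifications of the cubic Schr\"odinger equation \cite{Hani}, for this equation itself on $\R\times\T^2$ \cite{HPTV}, and for two integrable models, the Szeg\H{o} equation \cite{Poc,GG} and the Calogero--Moser derivative Schr\"odinger equation \cite{GL}.
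Recent preprints of Chen construct infinite cascades for the half-wave equation on $\R$ \cite{Chen1} and for the cubic Schr\"odinger equation on $\T^2$ \cite{Chen2}.

These examples involve a compact direction, a degenerate dispersion, or complete integrability.
For \eqref{eq1}, waves of different frequencies separate and do not meet again, which works against a cascade.
To our knowledge, no solution of a KdV type equation on $\R$ was known to be bounded in the energy space and unbounded in a higher Sobolev space.

\subsection{Main Results}

We work with distributional solutions, as in \cite{MT}.

\begin{defn}\label{def}
Let $s>\frac12$ and $T>0$.
An \textit{$H^s$-solution on $[0,T]$} is a function $u\in L^\infty(]0,T[;H^s(\R))\cap C([0,T];L^2(\R))$ that satisfies \eqref{eq1} in the sense of distributions, together with \eqref{initial}.
A \textit{global $H^s$-solution} is an $H^s$-solution on $[0,T]$ for every $T>0$.
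\end{defn}

Let $H^\infty(\R)=\bigcap_rH^r(\R)$, with its usual Fr\'echet topology, and set
\begin{equation}\label{kappa}
\kappa(\al,s)=\frac{s-\al/2}{\al+1}.
\end{equation}

\begin{thm}\label{theo1}
Let $\al\in[1,2]$ and assume Hypothesis \ref{hyp1}.
There is a dense $G_\delta$ subset $\mathcal G$ of $H^\infty(\R)$ with the following property.
If $u_0\in\mathcal G$, $s>\frac\al2$ and $u$ is a global $H^s$-solution of \eqref{eq1}--\eqref{initial}, then
\begin{equation}\label{growth}
\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{(\log\log t)^\kappa}=+\infty
\qquad\text{for all }\kappa<\kappa(\al,s).
\end{equation}
The same statement holds with $H^\infty(\R)$ replaced by $H^r(\R)$, for any $r\ge1$.
\end{thm}

Theorem \ref{theo1} does not use any well-posedness theory.
For the gKdV equation with $p>2$, the next result shows that no regularity up to $H^3$ is lost in finite time, so that the growth does take place as $t\to+\infty$.

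\begin{thm}\label{theo2}
Let $\al=2$ and assume Hypothesis \ref{hyp1} with $2<p<3$.
For every $u_0\in H^3(\R)$, the problem \eqref{eq1}--\eqref{initial} has a global $H^3$-solution, which is bounded in $H^1(\R)$.
Every $H^s$-solution with $s>\frac12$ and the same initial datum coincides with it.
\end{thm}

Combining the two theorems, we obtain:

\begin{cor}[Generic unbounded orbits for gKdV]\label{cor1}
Let $2<p<3$ and fix either sign in \eqref{gKdV}.
For $u_0$ in a dense $G_\delta$ subset of $H^\infty(\R)$, the global solution of \eqref{gKdV} satisfies
\[
\sup_{t\ge0}\|u(t)\|_{H^1}<\infty,\qquad
\limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{(\log\log t)^\kappa}=+\infty
\]
for all $s\in\,]1,3]$ and $\kappa<\frac{s-1}3$.
\end{cor}

\begin{rem}
The condition $s>1$ in Corollary \ref{cor1} is optimal.
The values $p=2$ and $p=3$ cannot be added to Hypothesis \ref{hyp1}: for $\al=2$ and $f(u)=u^2$ or $\pm u^3$, every solution with datum in $H^\infty(\R)$ is bounded in every $H^s(\R)$.
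Since $\mathcal G$ is dense, it contains arbitrarily small data.
\end{rem}

\begin{rem}
We indicate the limits of these results.
When $\al<2$ or $p<2$, we do not prove that regularity persists.
In these cases Theorem \ref{theo1} says that a generic solution either fails to be bounded in $H^s$ on some finite time interval or satisfies \eqref{growth}.
Our nonlinearities are not analytic at the origin, so they lie outside the class considered in \cite{MT}, and the method gives nothing for polynomial $f$.
Finally, we do not expect the rate in \eqref{growth} to be sharp.
\end{rem}

\subsection{Outline of The Proof}

Write $u=\e v$ and $h=\e^{p-1}\ll1$, so that
\begin{equation}\label{eqv}
\p_tv+L_{\al+1}v+h\,\p_x(f(v))=0 .
\end{equation}
Two wave trains of length $h^{-1}$ with different frequencies overlap during a time $h^{-1}$, which is enough for a nonlinear effect of order one.
In terms of $u$, their $L^2$-norm is $\e h^{-1/2}=\e^{(3-p)/2}$.
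For $p<3$, arbitrarily small solutions can therefore interact strongly.
Moreover, since $p$ is not an integer, resonances of all orders appear at the first order in $h$.

We use a single resonance,
\[
n\xi_1=2n\xi_2+2\xi_3+\xi_0,\qquad
n\xi_1^{\al+1}=2n\xi_2^{\al+1}+2\xi_3^{\al+1}+\xi_0^{\al+1},
\]
where $n$ is a large integer, the \textit{pump} frequencies $\xi_1,\xi_2,\xi_3$ are of size one, and the \textit{signal} frequency $\xi_0$ is of size $n^{1/(\al+1)}$.
It allows a fixed fraction of the energy of the first pump to go to the signal.
A single resonance of high order is also used by Giuliani \cite{Giu}, with the degree of the nonlinearity as the large parameter.

The main difficulty is that the resonant coupling is exponentially small in $n$, whereas the nonlinear frequency shifts are not.
Left to themselves, the waves fall out of resonance almost at once.
To prevent this, we let them travel on a positive mean flow $B(hx)$.
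At leading order $B$ does not evolve, and it acts as a variable refractive index.
We choose $B$ so that it cancels the nonlinear detuning exactly, which yields a steady solution of the amplitude equations that converts the pumps into the signal.
This is inspired by phase matching in nonlinear optics \cite{ABDP} and by autoresonance in nonuniform media \cite{Fr}.
Outside the conversion region we raise $B$ to a large constant.
This switches off the coupling and lets us truncate the waves.

We then build an approximate solution of arbitrary order by weakly nonlinear geometric optics, in the spirit of \cite{JMR,CDS}.
Like the solutions in \cite{LMP}, it is bounded from below by a decaying weight, so that it never meets the singularity of $f$.
A relative entropy identity \cite{Daf} compares it with any solution in the sense of Definition \ref{def}.
Finally, we add many distant copies of the resulting datum to an arbitrary $u_0$ and apply Baire's theorem.
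Category arguments were used to produce unbounded orbits in \cite{Hani,GG}.

\subsection*{Plan of This Paper}
Section \ref{sec2} contains the notation and two lemmas on weak solutions.
In Section \ref{sec3} we select the frequencies and solve the amplitude equations; this is the core of the argument.
Section \ref{sec4} is devoted to the approximate solutions.
In Section \ref{sec5} we estimate their distance to true solutions and prove Theorems \ref{theo1} and \ref{theo2}.

\section{Notation and Basic Estimates}\label{sec2}

\subsection{Notation}

We set $\om(\zeta)=\zeta|\zeta|^\al$, so that $L_{\al+1}$ has symbol $-i\om(\zeta)$.
Changing $u$ into $-u$ if necessary, we assume that $a_+\ne0$.
We write $\N=\{0,1,\dots\}$, $\LR{x}=(1+|x|^2)^{1/2}$ and $\T=\R/2\pi\Z$.
The Fourier coefficients of a function $W$ of $\theta\in\T^3$ are denoted by $[W]_k$, $k\in\Z^3$; thus $[W]_0$ is its mean value.
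The operators $P_N$ and $P_{\le N}$ are the usual non-homogeneous Littlewood--Paley multipliers.
For $a\in\R$, $\mathbf P_a$ is the sharp Fourier projection on $[a-1,a+1]$.

The construction depends on an integer $n$ and on a number $h\in\,]0,1]$.
\textit{All statements involving $n$ are meant for $n$ sufficiently large.}
The constants $C$, and those implicit in $\les$, $\sim$ and $O(\cdot)$, may depend on $\al$, $f$, the Sobolev exponents and the order of the derivatives or expansions under consideration.
They never depend on $n$ or $h$.
We write
\[
a\preceq b\qquad\text{if}\qquad a\le\exp(e^{Cn})\,b
\]
for such a constant $C$.
The bound $a\preceq1$ is preserved by sums and products of a fixed number of terms.

For $g\in H^\infty(\R;\C)$ and $a\in\R$, let $g_{h,a}(x)=g(hx)e^{iax}$.
Then $\|g_{h,a}\|_{L^2}=h^{-1/2}\|g\|_{L^2}$ and, for $r\in\N$,
\begin{equation}\label{packet}
\begin{aligned}
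\|g_{h,a}\|_{H^r}&\les h^{-\frac12}\LR{a}^r\big(\|g\|_{L^2}+h\|g\|_{H^r}\big),\\
\|(1-\mathbf P_a)g_{h,a}\|_{L^2}&\le h^{\frac12}\|g'\|_{L^2}.
\end{aligned}
\end{equation}

\subsection{Basic Estimates}

An $H^s$-solution is weakly continuous in $H^s$.
By interpolation it is continuous in $H^{s'}$ for $s'<s$, and hence in $L^\infty$.
We set
\[
f(u|U)=f(u)-f(U)-f'(U)(u-U).
\]
For $U>0$ and $w\in\R$ we have
\begin{equation}\label{rel}
|f(U+w|U)|\les(U+|w|)^{p-2}w^2 .
\end{equation}
Indeed, by homogeneity we may take $U=1$.
Then \eqref{rel} is Taylor's formula if $|w|\le\frac12$, and otherwise the left-hand side is $O(|w|^p)$.

\begin{lem}\label{lem_rel}
Let $u$ be an $H^s$-solution on $[0,T]$ with $s>\frac12$.
Let $U\in L^\infty(]0,T[;H^3)$ be real-valued with $\p_tU\in L^\infty(]0,T[;L^2)$, and put $\cE=\p_tU+L_{\al+1}U+\p_xf(U)$.
Then $\|u-U\|_{L^2}^2$ is Lipschitz in time and
\begin{equation}\label{relid}
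\frac12\frac d{dt}\|u-U\|_{L^2}^2=-\int_\R \p_xU\,f(u|U)\,dx-\int_\R(u-U)\,\cE\,dx .
\end{equation}
\end{lem}

\begin{proof}
Since $f$ is locally Lipschitz and $f(0)=0$, $f(u)$ is bounded in $H^{1/2}$.
Let $u_N=P_{\le N}u$.
At each time, $f(u_N)\rightharpoonup f(u)$ in $H^{1/2}$ and $\p_xu_N\to\p_xu$ in $H^{-1/2}$.
As $\int f(u_N)\p_xu_N\,dx=0$, the pairing of $f(u)$ with $\p_xu$ vanishes.
Hence $\frac d{dt}\|u_N\|_{L^2}^2=2\int f(u)\,\p_xP_{\le N}^2u\,dx$ tends to zero boundedly, and $\|u(t)\|_{L^2}$ is constant.

Next, $\frac12\frac d{dt}\|U\|_{L^2}^2=\int U\cE\,dx$.
Since $\p_tu\in L^\infty(]0,T[;H^{-3})$ and $L_{\al+1}$ is skew-adjoint,
\[
\frac d{dt}\int uU\,dx=\int \p_xU\,\big(f(u)-f'(U)u\big)dx+\int u\,\cE\,dx .
\]
We conclude by using $\int \p_xU\,(f(U)-f'(U)U)\,dx=0$.
\end{proof}

\begin{lem}\label{lem_comp}
Let $s>\frac12$ and let $(u_j)$ be a sequence of $H^s$-solutions on $[0,T]$ which is bounded in $L^\infty(]0,T[;H^s)$.
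Assume that $u_j(0)\rightharpoonup u_0$ in $L^2$.
Then, along a subsequence, $u_j(t)\rightharpoonup u(t)$ in $H^s$ for every $t\in[0,T]$, where $u$ is an $H^s$-solution with datum $u_0$.
This remains true if $u_j$ solves the equation with a nonlinearity $f_j$ such that $f_j(0)=0$ and $f_j\to f$ in $C^1_{loc}(\R)$.
\end{lem}

\begin{proof}
The $u_j$ are uniformly Lipschitz with values in $H^{-3}$.
The Arzel\`a--Ascoli theorem gives the weak convergence, and the limit is bounded in $H^s$ and Lipschitz in $H^{-3}$, hence continuous in $L^2$.
For each $t$, the convergence is locally uniform in $x$.
We pass to the limit in the nonlinear term by dominated convergence.
\end{proof}

\section{Resonant frequencies and the amplitude equations}\label{sec3}

We first state the two results of this section.
Let $e_1,e_2,e_3$ be the canonical basis of $\Z^3$ and let
\[
e_0=(n,-2n,-2),\qquad \cK=\{0,\pm e_0,\pm e_1,\pm e_2,\pm e_3\}.
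\]
For $\xi=(\xi_1,\xi_2,\xi_3)$ and $k\in\Z^3$, we write $\om(\xi)=(\om(\xi_1),\om(\xi_2),\om(\xi_3))$ and
\[
\Omega_k=\om(k\cdot\xi)-k\cdot\om(\xi).
\]

\begin{prop}[Choice of the frequencies]\label{prop_freq}
There exists $\xi\in\R^3$ with $\xi_1=2$, $\xi_2\to1$ as $n\to\infty$, $\xi_3\in[3,4]$ and $\xi_0:=e_0\cdot\xi\sim n^{1/(\al+1)}$, such that $\Omega_k=0$ for $k\in\cK$ and
\begin{equation}\label{dioph}
|\Omega_k|\ge(n|k|)^{-19}\quad(k\notin\cK),\qquad
|k\cdot\xi|\ge(n|k|)^{-19}\quad(k\ne0).
\end{equation}
\end{prop}

Given such a $\xi$, we put $\La=\xi_0$ and $c_j=\om'(\xi_j)$ for $0\le j\le3$.
Then
\begin{equation}\label{speeds}
1\le c_1,c_2,c_3\le48<c_0\sim\La^\al,\qquad 0<\xi_j/c_j\le1 .
\end{equation}
For $A=(A_0,\dots,A_3)\in\C^4$, $B>0$ and $\theta\in\T^3$, we define
\[
Y(A,\theta)=\sum_{j=0}^3\big(A_je^{ie_j\cdot\theta}+\bar A_je^{-ie_j\cdot\theta}\big),\qquad
\cH(B,A)=[F(B+Y)]_0 .
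\]
Note that $\p_{\bar A_j}\cH=[f(B+Y)]_{e_j}$.
In the slow variables $(\tau,X)=(ht,hx)$, the amplitude equations associated with \eqref{eqv} on the mean flow $B(X)$ are
\begin{equation}\label{amp}
(\p_\tau-c_j\p_X)A_j=-i\xi_j\,\p_{\bar A_j}\cH(B(X),A),\qquad 0\le j\le3 .
\end{equation}

\begin{prop}[Frequency conversion]\label{prop_conv}
There exist $\tau_*\in[e^n,e^{Cn}]$, a function $B\in C^\infty(\R)$ and a smooth solution $A$ of \eqref{amp} on $[0,\tau_*]\times\R$ with the following properties.
\begin{enumerate}
\item $\LR{X}^{-3/4}\les B\les1$ and $4\sum_j|A_j|\le B$.
\item For every multi-index $\beta$, $|\p^\beta B|+|\p^\beta A|\preceq\LR{X}^{-3/4}$.
\item We have
\[
\|B\|_{L^2}^2\les\tau_*,\qquad \|A_0(0)\|_{L^2}^2\le e^{-n}\tau_*,\qquad
\|A_0(\tau_*)\|_{L^2}^2\gts\La^{-\al}\tau_* .
\]
\end{enumerate}
\end{prop}

The point of (3) is that the energy $\La^\al\|A_0\|^2_{L^2}$ of the signal is negligible at time $0$, while at time $\tau_*$ it is comparable to the total mass, uniformly in $n$.

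\begin{proof}[Proof of Proposition \ref{prop_freq}]
\textbf{Step 1:} A curve of resonances.
For $z\in[3,4]$ and $y\in[2,n]$, let $\xi=(2,1-\frac{y+2z}{2n},z)$.
Then $e_0\cdot\xi=y$ and
\[
\Omega_{e_0}=\om(y)+2n\,\om(\xi_2)+2\om(z)-2^{\al+1}n .
\]
This is negative for $y=2$ and positive for $y=n$, and its $y$-derivative is $\om'(y)-\om'(\xi_2)\sim y^\al$.
It thus has a unique zero $y=y(z)$, which is smooth and satisfies
\[
n\le\om(y)\le8n,\qquad y'=-2\,\frac{\om'(z)-\om'(\xi_2)}{\om'(y)-\om'(\xi_2)} .
\]
Therefore $y\sim n^{1/(\al+1)}$ and $|y'|+|y''|\les1$, so that $\xi_2\to1$ in $C^2([3,4])$ as $n\to\infty$.
Along this curve $\Omega_k=0$ for $k\in\cK$.
It remains to choose $z$.

\textbf{Step 2:} Transversality.
Consider the functions of $z$
\[
a_k=k\cdot\xi,\qquad b_k=k\cdot\om(\xi),\qquad G_k=\frac{a_kb_k'}{\al+1}-a_k'b_k .
\]
Since $\zeta\om'(\zeta)=(\al+1)\om(\zeta)$, we also have $G_k=a_k'\Omega_k-\frac1{\al+1}a_k\Omega_k'$.
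In particular $G_{e_0}=0$, and
\begin{equation}\label{Gk}
|G_k|\les|k|\,(|\psi|+|\psi'|)\qquad\text{for }\psi\in\{a_k,\Omega_k\}.
\end{equation}
Expanding the definition of $G_k$, we find
\[
G_k=\sum_{1\le i<j\le3}k_ik_jg_{ij},\qquad g_{ij}=(\xi_j^\al-\xi_i^\al)(\xi_i\xi_j'-\xi_i'\xi_j).
\]
The relation $G_{e_0}=0$ reads $ng_{12}=2g_{23}-g_{13}$.
Hence
\[
nG_k=m_1g_{13}+m_2g_{23},\qquad m_1=k_1(nk_3-k_2),\quad m_2=k_2(nk_3+2k_1).
\]
Here $g_{13}=2(z^\al-2^\al)\ge2$ and $g_{23}\to z^\al-1$ in $C^1([3,4])$.
It follows that
\begin{equation}\label{ratio}
|(g_{23}/g_{13})'|\gts1\quad\text{on }[3,4].
\end{equation}

If $m_1=m_2=0$, then $k=te_j$ for some $0\le j\le3$ and $t\in\frac12\Z$.
In this case $a_k=t\xi_j$ and $\Omega_k=(\om(t)-t)\om(\xi_j)$, so that \eqref{dioph} holds for every $z$.

\textbf{Step 3:} Measure estimate.
Let $(m_1,m_2)\ne(0,0)$, $\lambda=n|k|$ and $\psi\in\{a_k,\Omega_k\}$.
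Since $m_1$ and $m_2$ are integers, \eqref{ratio} shows that $n|G_k|\ge\lambda^{-4}$ outside a set of measure $O(\lambda^{-4})$.
Outside this set, \eqref{Gk} gives $|\psi|+|\psi'|\ge2\lambda^{-6}$.

The function $\psi'$ is Lipschitz with constant $C|k|^3\le\lambda^3$.
Divide $[3,4]$ into $O(\lambda^9)$ intervals of length at most $\frac12\lambda^{-9}$.
If one of them contains a point where $|\psi'|\ge\lambda^{-6}$, then $|\psi'|\ge\frac12\lambda^{-6}$ on all of it, and it meets $\{|\psi|\le\lambda^{-19}\}$ in a set of measure at most $4\lambda^{-13}$.
Altogether, $\{|\psi|\le\lambda^{-19}\}$ has measure $O(\lambda^{-4})$.
The sum of these measures over $k\in\Z^3\setminus\{0\}$ is $O(n^{-4})$, so some $z\in[3,4]$ satisfies \eqref{dioph}.
\end{proof}

We turn to Proposition \ref{prop_conv} and begin with the structure of $\cH$.
The integer relations between $e_0,\dots,e_3$ are the multiples of
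\[
\sigma=(\sigma_0,\dots,\sigma_3)=(1,-n,2n,2),\qquad\text{and we set}\quad S=\sum_j|\sigma_j|=3n+3 .
\]
Let $\eta\in\,]0,2^{-16}]$.
It will be fixed in Lemma \ref{lem_st}, independently of $n$.
In the region
\begin{equation}\label{region}
\tfrac12\le B\le2^{10},\qquad |A_j|\le2\eta\quad(0\le j\le3),
\end{equation}
the Taylor series of $F$ at $B$ gives
\begin{equation}\label{series}
\cH=\sum_{\substack{\beta,\beta'\in\N^4\\ \beta-\beta'\in\Z\sigma}}F^{(|\beta|+|\beta'|)}(B)\,\frac{A^\beta\bar A^{\beta'}}{\beta!\,\beta'!}.
\end{equation}
Write $A_j=\sqrt{\rho_j}\,e^{i\varphi_j}$ and $\Theta=\sigma\cdot\varphi$.
Collecting the terms with $\beta-\beta'=\pm m\sigma$, we get
\[
\cH=H_0(B,\rho)+\cR,\qquad \cR=2\sum_{m\ge1}H_m(B,\rho)\cos(m\Theta).
\]
The function $H_0$ does not depend on $n$.
It is analytic near $\rho=0$, and
\begin{equation}\label{H0}
H_0=F(B)+f'(B)\sum_j\rho_j+O(|\rho|^2).
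\end{equation}

\begin{lem}\label{lem_H}
In the region \eqref{region}, for $0\le j\le3$,
\begin{equation}\label{upper}
|\p_{\bar A_j}\cR|+|\p_\Theta\cR|+|\rho_j\p_{\rho_j}\cR|+|\rho_j\p_{\rho_j}\p_B\cR|\le(32\eta/B)^S .
\end{equation}
Moreover, there is $\Theta_*\in\{\pm\frac\pi2\}$ such that
\begin{equation}\label{lower}
\p_\Theta\cH(B,\rho,\Theta_*)\ge(\eta/8)^S
\end{equation}
if in addition $B\le2$, $\rho_0\ge e^{-3n}$ and $\rho_1,\rho_2,\rho_3\ge\eta^2/4$.
\end{lem}

\begin{proof}
We have
\[
\frac{F^{(q)}(B)}{q!}=\frac{a_+}{p+1}\binom{p+1}qB^{p+1-q},\qquad \Big|\binom{p+1}q\Big|\sim\LR{q}^{-p-2},
\]
where the lower bound uses that $p$ is not an integer.
By the multinomial formula, the moduli of the terms of degree $q$ in \eqref{series} add up to at most $C(16\eta/B)^q$.
Each of the differentiations in \eqref{upper} multiplies this bound by at most $Cq^2/\eta$.
Since $H_m$ contains only terms of degree at least $mS$, we obtain \eqref{upper}, as well as
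\[
2\sum_{m\ge2}m|H_m|\le(64\eta)^{2S}\le(\eta/16)^S .
\]
The terms of $H_1$ have degrees $S,S+2,\dots$, and $F^{(q+2)}(B)$ has the sign of $F^{(q)}(B)$ for $q>p+1$.
All these terms therefore have the same sign, which does not depend on $(B,\rho)$.
Keeping only the first one, we get
\[
|H_1|\ge\frac{|F^{(S)}(B)|}{S!}\prod_j\rho_j^{|\sigma_j|/2}\gts S^{-5}\Big(\frac\eta{4\sqrt e}\Big)^S .
\]
As $4\sqrt e<8$, this gives $|H_1|\ge(\eta/8)^S$.
Now \eqref{lower} follows from $\p_\Theta\cH=-2\sum_{m\ge1} mH_m\sin(m\Theta)$.
\end{proof}

The next lemma provides the mean flow that keeps the waves in resonance.
All the waves move to the left: they enter at $X=X_*$ and leave at $X=0$.

\begin{lem}\label{lem_st}
One can fix $\eta$ so that the following holds.
There exist $X_*\in\,]0,(8/\eta)^S]$, a smooth function $B^\st:[-1,X_*+1]\to[\frac12,2]$, and a smooth solution $A^\st$ of \eqref{amp} on $\R\times[-1,X_*+1]$ with $B=B^\st$, such that $|A^\st_j|\le\frac32\eta$ for all $j$ and
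\begin{equation}\label{inout}
|A_0^\st|\les\La^{-\al},\qquad |A_0^\st(\tau,0)|\sim\La^{-\al},\qquad |A_0^\st(\tau,X_*)|\le e^{-n}.
\end{equation}
Each derivative of $B^\st$ and $A^\st$ is $O(e^{Cn})$.
\end{lem}

\begin{proof}
Where the amplitudes do not vanish, \eqref{amp} is equivalent to
\begin{equation}\label{polar}
(\p_\tau-c_j\p_X)\rho_j=\sigma_j\xi_j\,\p_\Theta\cH,\qquad
(\p_\tau-c_j\p_X)\varphi_j=-\xi_j\,\p_{\rho_j}\cH .
\end{equation}
Let $d_j=\frac{\sigma_j\xi_j}{nc_j}$ and $d=\sum_jd_j$.
As $n\to\infty$,
\[
d_0\sim\La^{-2\al},\qquad d_1=-\frac{2^{1-\al}}{\al+1},\qquad d_2\to\frac2{\al+1},\qquad d_3\to0,
\]
and thus $d\sim1$.
For $J\in[e^{-2n},\eta^2]$, we put
\[
\rho_0(J)=d_0J,\qquad \rho_j(J)=\eta^2+d_jJ\quad(j=1,2,3).
\]
Then $\rho_j(J)\le\frac94\eta^2$ for all $j$, $\rho_0(J)\ge e^{-3n}$, and $\rho_j(J)\ge\frac12\eta^2$ for $j\ge1$.
Define the detuning
\[
\Phi(B,J)=\sum_{j=0}^3d_j\,\p_{\rho_j}\cH(B,\rho(J),\Theta_*).
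\]
By \eqref{H0} and \eqref{upper}, for $B\in[\frac12,2]$,
\[
|\Phi-df'(B)|+|\p_B\Phi-df''(B)|\le C\eta^2+Ce^{3n}(64\eta)^S,
\]
with $C$ independent of $\eta$.
The last term tends to zero as $n\to\infty$, and $|f''|\gts1$ on $[\frac12,2]$.
We can thus fix $\eta$ so small that $|\p_B\Phi|\gts1$ and that the equation
\begin{equation}\label{match}
\Phi(B,J)=df'(1)
\end{equation}
has a unique solution $B=b(J)\in\,]\frac12,2[$.
The function $b$ is smooth.
Since $\rho_j\ge e^{-3n}$, \eqref{series} shows that each derivative of $\cH$ in $(B,\rho,\Theta)$ is $O(e^{Cn})$.
The same is then true of $b$.

Let $J(X)$ solve
\[
J'=-n\,\p_\Theta\cH(b(J),\rho(J),\Theta_*),\qquad J(-1)=\eta^2 .
\]
By Lemma \ref{lem_H}, $(\eta/8)^S\le-J'\le e^{-2n}$ as long as $J\ge e^{-2n}$.
Hence $J$ reaches the value $e^{-2n}$ at a point $X_*+1$ with $0<X_*\le(8/\eta)^S$.
Moreover $J(0)\ge\frac12\eta^2$ and $J(X_*)\le2e^{-2n}$.

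We set $B^\st=b(J(X))$, $\rho_j=\rho_j(J(X))$ and $\varphi_j=\nu_j\tau+\psi_j(X)$, where
\[
(\nu_0,\dots,\nu_3)=(n\nu,\nu,0,0),\qquad \nu=\frac{df'(1)}{c_1^{-1}-c_0^{-1}},
\]
and where the $\psi_j$ satisfy
\[
c_j\psi_j'=\nu_j+\xi_j\,\p_{\rho_j}\cH(B^\st,\rho,\Theta_*),\qquad \sum_j\sigma_j\psi_j(0)=\Theta_* .
\]
We have $\sum_j\sigma_j\nu_j=0$, and \eqref{match} gives
\[
\sum_j\sigma_j\psi_j'=n\nu(c_0^{-1}-c_1^{-1})+n\Phi(b(J),J)=0 .
\]
Thus $\Theta\equiv\Theta_*$, and both equations in \eqref{polar} hold by construction.
The bounds \eqref{inout} follow from $|A_0^\st|^2=d_0J$.
The bounds on the derivatives follow by differentiating the equations for $J$ and $\psi_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_conv}]
\textbf{Step 1:} Definition of $B$ and $A$.
Let
\[
\tau_*=(16/\eta)^S,\qquad R=100\,\tau_*,
\]
so that $X_*\le2^{-S}\tau_*$.
Fix a smooth $g:\R\to\,]0,1]$ with $g=1$ on $[-1,1]$ and $g(y)=|y|^{-3/4}$ for $|y|\ge2$.
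Let $\chi_1,\chi_2$ be smooth cutoffs with values in $[0,1]$ and derivatives $O(1)$.
We require that $\chi_1=1$ on $[0,X_*]$ with support in $]-1,X_*+1[$, and that $\chi_2=1$ on $[-1,\tau_*+1]$ with support in $[-2,\tau_*+2]$.
We define
\[
B(X)=\chi_1(X)B^\st(X)+(1-\chi_1(X))\,2^{10}g(X/R).
\]
Then $\LR{X}^{-3/4}\les B\le2^{10}$, $\|B\|_{L^2}^2\les\tau_*$, and $B$ satisfies (2).

Let $\tilde F\in C_c^\infty(\R)$ be real-valued and equal to $F$ on $[\frac1n,2^{11}]$, with each derivative $O(n^C)$.
For the moment we consider \eqref{amp} with $\tilde F$ in place of $F$, and we regard $X$ as the evolution variable.
This is a system of transport equations with constant speeds and a smooth nonlinearity which is globally Lipschitz in $A$, with constant $O(n^C)$.
It therefore has global smooth solutions.
Put $X_-=0$ and $X_+=X_*$.
We define $A=A^\st$ for $X_-\le X\le X_+$, and for $\pm(X-X_\pm)>0$ we let $A$ be the solution with data
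\[
A(\tau,X_\pm)=\chi_2(\tau)A^\st(\tau,X_\pm),\qquad\tau\in\R .
\]
For $-1<\tau<\tau_*+1$ the traces on $X=X_\pm$ agree.
Since the system expresses the $X$-derivatives in terms of $\tau$-derivatives, $A$ is a smooth solution on $[0,\tau_*]\times\R$.

\textbf{Step 2:} Supports.
For $\pm(X-X_\pm)\ge0$, the characteristic of $A_j$ through $(\tau,X)$ meets the line $X=X_\pm$ at the time
\[
\tau_j=\tau+(X-X_\pm)/c_j .
\]
Let $j\ge1$, and let $l$ be the $j$-th component of $e_0$, so that $|l|\ge2$.
If $A_j=0$, then $Y$ is invariant under $\theta_j\mapsto\theta_j+2\pi/l$, and the right-hand side of the $j$-th equation vanishes.
By Gronwall's lemma along the characteristic,
\begin{equation}\label{supp}
A_j(\tau,X)=0\quad\text{if }\tau_j\notin[-2,\tau_*+2],\qquad j=1,2,3 .
\end{equation}
Where $A_1=A_2=A_3=0$, the right-hand side of the equation for $A_0$ is a real multiple of $iA_0$.
There, $|A_0|$ is constant along its characteristics.

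By \eqref{speeds}, we have $\pm(\tau_j-\tau_0)\ge0$ for $j\ge1$.
Suppose that $X\ge X_+$ and $\tau_0>\tau_*+2$, or that $X\le X_-$ and $\tau_0<-2$.
Then \eqref{supp} shows that the pumps $A_1,A_2,A_3$ vanish on the characteristic of $A_0$ between $(\tau,X)$ and $(\tau_0,X_\pm)$, so that $A(\tau,X)=0$.
Consequently, for $0\le\tau\le\tau_*$,
\begin{equation}\label{supp0}
\operatorname{supp}A(\tau)\subset[-c_0(\tau+2),\,2c_0\tau_*].
\end{equation}

\textbf{Step 3:} Size of the amplitudes.
We claim that
\begin{equation}\label{const}
\big|\,|A_j(\tau,X)|-\chi_2(\tau_j)|A_j^\st(\tau_j,X_\pm)|\,\big|\le e^{-n},\qquad 0\le j\le3,
\end{equation}
for all $\tau\in\R$, when $\pm(X-X_\pm)>0$ and $|X|\le R$.
As long as $\sup_\tau|A_j|\le2\eta$ for all $j$, we are in the region \eqref{region}, where $\tilde F$ may be replaced by $F$.
The term $\p_{\bar A_j}H_0=A_j\p_{\rho_j}H_0$ does not change $|A_j|$.
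By \eqref{speeds} and \eqref{upper}, the variation of $|A_j|$ along its characteristic is at most
\[
\Big|\int_{X_\pm}^X(32\eta/B)^S\,dX'\Big|\le(64\eta)^S+R\,(\eta/32)^S=(64\eta)^S+100\cdot2^{-S}\le e^{-n}.
\]
Since $\frac32\eta+e^{-n}<2\eta$, the claim follows by continuity in $X$.

Now let $0\le\tau\le\tau_*$ and $|X|\ge R$.
The characteristic of $A_0$ from $(\tau,X)$ to the line $|X|=R$ lies in $\{\tau\ge0,\,X\ge R\}$ or in $\{\tau\le\tau_*,\,X\le-R\}$.
The pumps vanish on these two sets, by \eqref{speeds}, \eqref{supp} and the choice of $R$.
Hence \eqref{const} with $j=0$ remains true at $(\tau,X)$.

\textbf{Step 4:} Conclusion.
Let $0\le\tau\le\tau_*$.
For $|X|\le R$ we have $4\sum_j|A_j|\le32\eta\le B$.
At the points of the support of $A$ with $|X|\ge R$, the pumps vanish, $|A_0|\les\La^{-\al}$ by \eqref{inout} and \eqref{const}, and $B\gts c_0^{-3/4}\sim\La^{-3\al/4}$ by \eqref{supp0}.
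This proves (1).

It also shows that $B+Y\in[\frac1n,2^{11}]$ wherever $A\ne0$.
Where $A=0$, the nonlinearities associated with $F$ and $\tilde F$ both vanish.
So $A$ solves the original system \eqref{amp} on $[0,\tau_*]\times\R$.

Outside $[X_-,X_+]$, each $\p_\tau^mA$ with $m\ge1$ solves the linearization of the system with $\tilde F$.
Its coefficients are $O(n^C)$, and its source is bounded by $n^C$ times a polynomial in the derivatives of lower order.
By Gronwall's lemma and induction on $m$, we get $|\p_\tau^mA|\preceq1$ for $|X|\le2c_0\tau_*\le e^{Cn}$.
The other derivatives are obtained from the equation.
With Lemma \ref{lem_st} and \eqref{supp0}, this proves (2).

Finally, \eqref{inout} and \eqref{const} give $|A_0(0,X)|\le2e^{-n}$ for $X\ge X_*$.
By \eqref{supp0},
\[
\|A_0(0)\|_{L^2}^2\le 2c_0+X_*+8c_0\tau_*e^{-2n}\le e^{-n}\tau_* .
\]
For $\tau=\tau_*$ and $-c_0\tau_*\le X\le0$ we have $\tau_0\in[0,\tau_*]$, and hence $|A_0|\gts\La^{-\al}$.
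Therefore $\|A_0(\tau_*)\|_{L^2}^2\gts c_0\tau_*\La^{-2\al}\sim\La^{-\al}\tau_*$, which completes the proof of (3).
\end{proof}

\section{Approximate solutions}\label{sec4}

We keep $\xi$, $\tau_*$, $B$ and $A$ as in Section \ref{sec3}.

\begin{defn}
A smooth real-valued function $W(\tau,X,\theta)$ on $[0,\tau_*]\times\R\times\T^3$, depending on $n$ and $h$, is \textit{admissible} if $|\p^\beta W|\preceq\LR{X}^{-3/4}$ for every multi-index $\beta$.
We associate with it the function
\[
W^h(t,x)=W\big(ht,hx,x\xi+t\om(\xi)\big),\qquad 0\le t\le\tau_*/h,\quad x\in\R .
\]
\end{defn}

Since $\LR{X}^{-3/4}\in L^2(\R)$, an admissible function satisfies, for every $r\in\N$,
\begin{equation}\label{trace}
\sup_\tau\sum_{k\in\Z^3}\LR{k}^r\|[W]_k(\tau)\|_{H^r}\preceq1,\qquad
\sup_t\|W^h(t)\|_{H^r}\preceq h^{-\frac12}.
\end{equation}
The second bound follows from the first one and \eqref{packet}.
By Proposition \ref{prop_conv}, the function
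\[
V^{(0)}=B(X)+Y(A(\tau,X),\theta)
\]
is admissible, and
\begin{equation}\label{V0}
\LR{X}^{-3/4}\les V^{(0)}\les1,\qquad |\xi\cdot\p_\theta V^{(0)}|\le\La V^{(0)} .
\end{equation}

\begin{prop}\label{prop_wkb}
Let $M\ge3$ be an integer.
There is $C_M>0$ such that for $0<h\le\exp(-e^{C_Mn})$ one can find an admissible $W$ for which $v=(V^{(0)}+hW)^h$ satisfies
\begin{equation}\label{vpos}
0<v\les1,\qquad|\p_xv|\les\La v,
\end{equation}
and
\begin{equation}\label{resid}
\sup_{0\le t\le\tau_*/h}\|\p_tv+L_{\al+1}v+h\,\p_xf(v)\|_{L^2}\preceq h^{M-\frac12}.
\end{equation}
\end{prop}

\begin{proof}
We use three stability properties of admissible functions.

(a) If $V,W_1,\dots,W_l$ are admissible, $l\ge0$, and $V\gts\LR{X}^{-3/4}$, then $f^{(l)}(V)W_1\cdots W_l$ is admissible.
Indeed, $f^{(l)}(V)$ is a multiple of $V^{p-l}$, so each derivative of this product is $\preceq\LR{X}^{-3p/4}$.
For the same reason, each derivative of $f'(V)$ is $\preceq1$.

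(b) A Fourier multiplier in $\theta$ that preserves real functions and has a symbol $O((n\LR{k})^C)$ preserves admissibility.

(c) So does $L_{\al+1}$, acting in the variable $X$.
Indeed, the function $\om(\zeta)(1+\zeta^2)^{-3}$ belongs to $W^{2,1}(\R)$.
Thus $L_{\al+1}$ is the composition of $(1-\p_X^2)^3$ with the convolution by a kernel which is $O(\LR{X}^{-2})$.

\textbf{Step 1:} Expansion of the equation.
For admissible $V$, we have $(\p_t+L_{\al+1})V^h=(\cL V)^h$, where $\cL$ acts on the mode $k$ as
\[
h\p_\tau+ik\cdot\om(\xi)-i\om(k\cdot\xi-ih\p_X).
\]
We define operators $\cL_m$ mode by mode.
For all $k$, let
\[
\cL_0=-i\Omega_k,\qquad\cL_1=\p_\tau-\om'(k\cdot\xi)\p_X .
\]
For $k\ne0$ and $m\ge2$, let $\cL_m=-\frac i{m!}\om^{(m)}(k\cdot\xi)(-i\p_X)^m$.
For $k=0$, let $\cL_2=h^{\al-1}L_{\al+1}$ and $\cL_m=0$ for $m\ge3$; the factor $h^{\al-1}\le1$ is treated as a parameter.
By \eqref{dioph}, (b) and (c), each $\cL_m$ preserves admissibility.

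On the mode $k=0$ we have exactly $\cL=\sum_{m<M}h^m\cL_m$.
For the other modes we use that, for $a\ne0$ and $b\in\R$,
\[
\Big|\om(a+b)-\sum_{m<M}\frac{\om^{(m)}(a)}{m!}b^m\Big|\les|b|^M|a|^{\al+1-M}.
\]
This is Taylor's formula if $|b|\le|a|/2$.
Otherwise each term on the left satisfies the bound, since $M\ge\al+1$.
By Plancherel's theorem, \eqref{dioph} and \eqref{trace}, every admissible $V$ therefore satisfies
\begin{equation}\label{linrem}
\sup_\tau\sum_k\Big\|\Big[\cL V-\sum_{m<M}h^m\cL_mV\Big]_k\Big\|_{L^2}\preceq h^M .
\end{equation}

We look for $V=\sum_{m<M}h^mV^{(m)}$.
The coefficients of the formal expansion of $f(V)$ in powers of $h$ are $f_0=f(V^{(0)})$ and
\[
f_m=\sum_{l=1}^m\frac{f^{(l)}(V^{(0)})}{l!}\sum_{\substack{m_1+\dots+m_l=m\\ m_1,\dots,m_l\ge1}}V^{(m_1)}\cdots V^{(m_l)},\qquad m\ge1 .
\]
We put $f_m=0$ for $m<0$.
Since $\p_x$ corresponds to $\xi\cdot\p_\theta+h\p_X$, the coefficient of $h^m$ in \eqref{eqv} is
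\[
E_m=\sum_{l=0}^m\cL_lV^{(m-l)}+\xi\cdot\p_\theta f_{m-1}+\p_Xf_{m-2}.
\]

\textbf{Step 2:} Construction of the profiles.
Let $\Pi$ be the projection on the modes $k\in\cK$.
It commutes with each $\cL_m$, and $\Pi\cL_0=0$.
We have $E_0=0$.
We also have $\Pi E_1=0$: its mode $0$ is $\p_\tau B$, and its other modes vanish by \eqref{amp}.

Let $m\ge1$.
Assume that we have admissible $V^{(0)},\dots,V^{(m-1)}$ such that $E_0=\dots=E_{m-1}=0$ and $\Pi E_m=0$; the last condition does not involve $V^{(m)}$.
The equation $(1-\Pi)E_m=0$ determines $(1-\Pi)V^{(m)}$ by division by $\Omega_k$.
This function is admissible by \eqref{dioph}, (a) and (b).

Next, $\Pi E_{m+1}=0$ is an equation for $Z=\Pi V^{(m)}$ of the form
\[
\cL_1Z+\Pi\,\xi\cdot\p_\theta\big(f'(V^{(0)})Z\big)=G,
\]
where $G=\Pi G$ is known and admissible.
We solve it with $Z=0$ at $\tau=0$.
The nine functions $\LR{X}^{3/4}[Z]_k$, $k\in\cK$, satisfy a linear system of transport equations with constant speeds, whose coefficients of order zero are $O(\La+c_0)=O(n)$.
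Integrating along the characteristics and using Gronwall's lemma, we obtain
\[
\sup\LR{X}^{3/4}|Z|\les e^{Cn\tau_*}\sup\LR{X}^{3/4}|G|\preceq1 .
\]
Each $\p_X^lZ$ solves the same system, with a source that involves derivatives of $G$ and $f'(V^{(0)})$ and lower order derivatives of $Z$.
By induction it satisfies the same bound.
The $\tau$-derivatives are given by the equation, and $Z$ is real by uniqueness.
Thus $V^{(m)}$ is admissible, which closes the induction.

\textbf{Step 3:} Conclusion.
Let $W=\sum_{m=1}^{M-1}h^{m-1}V^{(m)}$ and $V=V^{(0)}+hW$.
If $C_M$ is large enough, then by \eqref{V0}
\[
h\big(|W|+|\xi\cdot\p_\theta W|+|\p_XV|\big)\le\tfrac12V^{(0)} .
\]
This and \eqref{V0} give \eqref{vpos}.
By Taylor's formula with integral remainder and (a), the function $h^{-M}(f(V)-\sum_{m<M}h^mf_m)$ is admissible.
Since $E_m=0$ for $m<M$, it follows that
\[
h^{-M}\Big(\sum_{m<M}h^m\cL_mV+h(\xi\cdot\p_\theta+h\p_X)f(V)\Big)
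\]
is admissible.
Now \eqref{resid} follows from \eqref{trace} and \eqref{linrem}.
\end{proof}

\section{Estimate for the difference}\label{sec5}

We now compare the approximate solution with an arbitrary solution that has the same initial datum.
This yields the transfer of energy on which Theorem \ref{theo1} rests.

\begin{prop}\label{prop_main}
Let $s>\frac12$ and $r\in\N$.
For every large $n$, there exist $\phi\in H^\infty(\R)$, $\mu\in\,]0,e^{-n}]$ and $T\in[1,\exp(e^{Cn})]$ such that
\begin{equation}\label{small}
\|\phi\|_{H^r}\les\mu,
\end{equation}
and such that every $H^s$-solution $u$ on $[0,T]$ with $u(0)=\phi$ and $\|u\|_{L^\infty(]0,T[;H^s)}\le e^n$ satisfies
\begin{equation}\label{large}
\|\mathbf P_\La u(T)\|_{L^2}\gts\La^{-\frac\al2}\mu .
\end{equation}
In particular, $\|u(T)\|_{H^s}\gts n^{\kappa(\al,s)}\mu$.
\end{prop}

\begin{proof}
Let $s_1=\min\{s,1\}$ and $\vartheta=1-\frac1{2s_1}>0$.
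Fix an integer $M\ge3$ such that
\begin{equation}\label{M}
\vartheta(M-2)\ge1+\frac1{p-1}.
\end{equation}
We take $h=\exp(-e^{C_1n})$.
Here $C_1$ is chosen larger than $C_M$ and than the finitely many constants hidden in the signs $\preceq$ below.
This is possible because those constants do not depend on $h$.
Each quantity $\preceq1$ below is then at most $h^{-\delta}$ for any fixed $\delta>0$, provided that $n$ is large.

With $v$ given by Proposition \ref{prop_wkb}, we set
\[
\e=h^{\frac1{p-1}},\qquad U=\e v,\qquad\phi=U(0),\qquad T=\tau_*/h,\qquad\mu=\e h^{-\frac12}\tau_*^{\frac12}.
\]
Since $p<3$, $\e h^{-1/2}$ is a positive power of $h$.
Hence $\mu\le e^{-n}$, and $\|U(t)\|_{H^1}\le1$ by \eqref{trace}.
By \eqref{packet}, \eqref{trace} and Proposition \ref{prop_conv}, $\phi$ belongs to $H^\infty(\R)$ and
\[
\|\phi\|_{H^r}\les\e h^{-\frac12}\Big(\|B\|_{L^2}+\sum_{j=1}^3\|A_j(0)\|_{L^2}+\La^r\|A_0(0)\|_{L^2}+h^{\frac12}\Big)\les\mu .
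\]
This is \eqref{small}.

By the homogeneity of $f$ and \eqref{resid}, the residual $\cE$ of $U$ in \eqref{eq1} satisfies $\|\cE\|_{L^2}\preceq\e h^{M-1/2}$.
Let $w=u-U$.
Lemma \ref{lem_rel}, \eqref{rel} and \eqref{vpos} give
\[
\frac d{dt}\|w\|_{L^2}^2\le C\La\,(\e+\|w\|_{L^\infty})^{p-1}\|w\|_{L^2}^2+2\|\cE\|_{L^2}\|w\|_{L^2}.
\]
Assume that $\|w\|_{L^\infty}\le\e$ on $[0,t]$ for some $t\le T$.
Since $w(0)=0$ and $\e^{p-1}T=\tau_*$, Gronwall's lemma yields
\[
\|w(t)\|_{L^2}\le e^{C\La\tau_*}\,T\sup_{[0,T]}\|\cE\|_{L^2}\preceq\e h^{M-\frac32},
\]
and therefore
\begin{equation}\label{wL2}
\|w(t)\|_{L^2}\le\e h^{M-2}.
\end{equation}
By interpolation and \eqref{M},
\[
\|w(t)\|_{L^\infty}\les\|w(t)\|_{L^2}^\vartheta\|w(t)\|_{H^{s_1}}^{1-\vartheta}\les e^nh\,\e ,
\]
so that $\|w(t)\|_{L^\infty}\le\e/2$.
As $w$ is continuous in $L^\infty$, \eqref{wL2} holds on all of $[0,T]$.

The function $(V^{(0)})^h(T)$ is a sum of nine terms $g_{h,a}$ with $a\in\{0,\pm\xi_0,\dots,\pm\xi_3\}$ and $\|g'\|_{L^2}\preceq1$.
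We have $\mathbf P_\La\mathbf P_a=0$ unless $a=\La$.
By \eqref{packet}, \eqref{trace} and \eqref{wL2},
\[
\|\mathbf P_\La u(T)\|_{L^2}\ge\e h^{-\frac12}\big(\|A_0(\tau_*)\|_{L^2}-Ch^{\frac12}\big).
\]
Now \eqref{large} follows from Proposition \ref{prop_conv} (3).
The last assertion follows from $\La\sim n^{1/(\al+1)}$.
\end{proof}

\subsection{Proof of Theorem \ref{theo1}}

\begin{proof}
Let $\mathcal X$ be the space of initial data, that is, $H^\infty(\R)$ or a Sobolev space of order at least one.
For $s>\frac\al2$, $0<\kappa<\kappa(\al,s)$ and $Q\ge1$, let $\cF=\cF(s,\kappa,Q)$ be the set of those $u_0\in\mathcal X$ for which there is a global $H^s$-solution with
\begin{equation}\label{apriori}
\|u(t)\|_{H^s}\le Q\big(\log\log(t+e^e)\big)^\kappa\qquad\text{for all }t\ge0 .
\end{equation}
By Lemma \ref{lem_comp} and a diagonal argument, $\cF$ is closed.
We show that it has empty interior.

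Otherwise there are $u_0\in\mathcal X$, $r\in\N$ and $\delta>0$ such that $u_0+\psi\in\cF$ whenever $\psi\in H^\infty(\R)$ and $\|\psi\|_{H^r}<\delta$.
Let $\phi$, $\mu$ and $T$ be given by Proposition \ref{prop_main}, and write \eqref{small} as $\|\phi\|_{H^r}\le C_0\mu$.
Let $N$ be the integer part of $(\delta/(2C_0\mu))^2$.
Since $\mu\le e^{-n}$, we have $N\mu^2\sim\delta^2$ for large $n$.
For $y>0$, set
\[
\psi_y=\sum_{j=1}^N\phi(\cdot-jy).
\]
We keep $n$ fixed and let $y\to\infty$.
Then $\|\psi_y\|_{H^r}^2\to N\|\phi\|_{H^r}^2\le\delta^2/4$.
For large $y$ there is thus a solution $u_y$ with datum $u_0+\psi_y$ that satisfies \eqref{apriori}.
Since $T\le\exp(e^{Cn})$,
\begin{equation}\label{bound}
\sup_{0\le t\le T}\|u_y(t)\|_{H^s}\le CQ\,n^\kappa\le e^n .
\end{equation}

For $1\le j\le N$, we have $u_y(0,\cdot+jy)\rightharpoonup\phi$ in $L^2$.
By Lemma \ref{lem_comp}, along a sequence $y\to\infty$, $u_y(t,\cdot+jy)\rightharpoonup u^{(j)}(t)$ in $H^s$ for all $j$ and all $t\in[0,T]$.
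Each $u^{(j)}$ is an $H^s$-solution with datum $\phi$ that satisfies \eqref{bound}.
Proposition \ref{prop_main} gives
\[
\Sigma:=\sum_{j=1}^N\|u^{(j)}(T)\|_{H^s}^2\gts N\mu^2n^{2\kappa(\al,s)}\sim\delta^2n^{2\kappa(\al,s)} .
\]
On the other hand, let $z_y=\sum_ju^{(j)}(T,\cdot-jy)$.
Then both $\|z_y\|_{H^s}^2$ and $(u_y(T),z_y)_{H^s}$ tend to $\Sigma$.
By the Cauchy--Schwarz inequality and \eqref{bound}, $\Sigma\les Q^2n^{2\kappa}$.
Since $\kappa<\kappa(\al,s)$, the two bounds on $\Sigma$ are incompatible for large $n$.

Let $\mathcal G$ be the complement of the union of the sets $\cF(s,\kappa,Q)$ with rational parameters.
By Baire's theorem it is a dense $G_\delta$ subset of $\mathcal X$.
Suppose that \eqref{growth} fails for some global $H^s$-solution with datum $u_0$ and some $\kappa<\kappa(\al,s)$.
Choose rational numbers $s'\in\,]\frac\al2,s]$ and $\kappa'>0$ with $\kappa\le\kappa'<\kappa(\al,s')$.
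Since $u$ is bounded in $H^s$ on bounded time intervals, $u_0\in\cF(s',\kappa',Q)$ for some integer $Q$.
Hence $u_0\notin\mathcal G$.
\end{proof}

\subsection{Proof of Theorem \ref{theo2}}

\begin{proof}
Here $f\in C^2(\R)$.
Let $U$ be an $H^3$-solution and $u$ an $H^s$-solution on $[0,T]$ with the same datum.
Both are bounded, so $|f(u|U)|\les|u-U|^2$.
Since $\p_xU$ is also bounded, \eqref{relid} and Gronwall's lemma give $u=U$.

For the existence we use the following case of \cite[Theorem 1.1 and Corollary 1.3]{MT}: if $\al=2$, $f$ is entire and $|F(y)|\les1+y^4$, then every datum in $H^\infty(\R)$ generates a global solution in $C([0,\infty[;H^\infty(\R))$.
For $0<\delta\le1$, let $f_\delta$ be the convolution of $f$ with the centered Gaussian density of variance $\delta$, minus its value at the origin.
It is entire, $f_\delta\to f$ in $C^2_{loc}(\R)$ as $\delta\to0$, and its primitive satisfies $|F_\delta(y)|\les y^2+y^4$ uniformly in $\delta$.
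Let $u$ be the global solution with nonlinearity $f_\delta$ and datum $P_{\le1/\delta}u_0$.

By the conservation laws and the inequality $\|u\|_{L^4}^4\les\|u\|_{L^2}^3\|\p_xu\|_{L^2}$, $u$ is bounded in $H^1$ uniformly in $t$ and $\delta$.
The constants below depend only on this bound and on $f$.
By Lemma \ref{lem_comp}, it suffices to bound $u$ in $H^3$ on bounded time intervals, uniformly in $\delta$.

Let $z=\p_tu$.
The equation shows that $2+\|z\|_{L^2}\sim1+\|u\|_{H^3}$.
Differentiating it in time, we find
\begin{equation}\label{z}
\frac d{dt}\|z\|_{L^2}^2=-\int_\R f_\delta''(u)\,\p_xu\,z^2dx\les\|\p_xu\|_{L^\infty}\|z\|_{L^2}^2 .
\end{equation}
Let $I=[t_0,t_0+l]$ with $l\le1$, and let $Z=2+\sup_I\|z\|_{L^2}$.
We estimate $\|\p_xu\|_{L^1_IL^\infty_x}$ by the method of Koch and Tzvetkov \cite{KT}, starting from the Strichartz estimate of \cite{KPV},
\[
\|D_x^{1/4}e^{-t\p_x^3}\psi\|_{L^4_tL^\infty_x}\les\|\psi\|_{L^2}.
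\]
Let $N>1/l$ be dyadic.
On an interval $I'$ of length at most $1/N$, Duhamel's formula gives
\[
\|P_Nu\|_{L^4_{I'}L_x^\infty}\les N^{-\frac14}\big(\|P_Nu\|_{L^\infty_{I'}L_x^2}+\|\p_xf_\delta(u)\|_{L^1_{I'}L_x^2}\big)\les N^{-\frac54}.
\]
By H\"older's inequality in time, $\|\p_xP_Nu\|_{L^1_{I'}L^\infty_x}\les N^{-1}$.
Covering $I$ by $O(Nl)$ such intervals, we obtain $\|\p_xP_Nu\|_{L^1_IL^\infty_x}\les l$.
We use this bound for $1/l<N<Z$.
For $N\le1/l$ and for $N\ge Z$, Bernstein's inequality gives the bounds $lN^{1/2}$ and $lN^{-3/2}Z$ respectively.
Summing over $N$, we get
\[
\|\p_xu\|_{L^1_IL^\infty_x}\les1+l\log Z .
\]
With \eqref{z}, this yields $Z\le C(2+\|z(t_0)\|_{L^2})Z^{Cl}$.
We fix $l$ so that $Cl\le\frac12$, and conclude that $Z\les(2+\|z(t_0)\|_{L^2})^2$.
Since $l$ does not depend on $t_0$ or $\delta$, iterating this inequality gives the required bound.
\end{proof}

\end{document}
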